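\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{maintheorem}{Theorem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\td}{\operatorname{td}}
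\newcommand{\spe}{\operatorname{sp}}

\begin{document}

\title{From dual complexes to the non-existence of toric degenerations of hyperk\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, apart from K3 surfaces, no hyperk\"ahler manifold of known deformation type is birational to the general fibre of a toric degeneration in the sense of Gross and Siebert. In dimensions divisible by four the same holds for every deformation type. The obstruction is topological: we show that the dual complex of any toric degeneration has vanishing rational Pontryagin classes. We also extend the count of 24 singular points on a degenerate K3 surface to all good type III degenerations of hyperk\"ahler manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Complex tori, strict Calabi--Yau manifolds and hyperk\"ahler manifolds are the three kinds of factor in the Beauville--Bogomolov decomposition \cite{Beauville}. The Gross--Siebert programme \cite{GS06,GS11} builds varieties with trivial canonical bundle, together with their mirrors, out of integral affine manifolds with singularities. The link between the two is a \emph{toric degeneration}: a family whose special fibre is a union of toric varieties, and which is toric near the zero-dimensional strata. Examples include Mumford's degenerations of abelian varieties and the Batyrev--Borisov complete intersections \cite{Gross05}. In the introduction to \cite{GS11}, Gross and Siebert write that ``one may even hope to obtain all deformation classes of varieties with trivial canonical bundle which contain maximally unipotent boundary points''.

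In this paper, we show that this hope fails for every known deformation class of hyperk\"ahler manifolds of dimension greater than two.

These classes do contain maximally unipotent, or type III, boundary points \cite{Soldatenkov}. The dual complex of a minimal type III degeneration in dimension $2n$ is a rational homology $\CC\PP^n$ \cite{KLSV}. It is homeomorphic to $\CC\PP^n$ for Hilbert schemes and generalised Kummer varieties of degenerating surfaces \cite{BM}. Shafi and Tschanz \cite{ST} constructed good type III degenerations of Hilbert schemes of K3 surfaces, and degenerations of generalised Kummer varieties are constructed in \cite{HHZ,KH}. For a K3 surface, the dual complex is an integral affine sphere with 24 singular points, counted with multiplicity. The problem of extending this picture to higher dimension is posed in \cite{ST}. We find that the count extends, but that the affine singularities cannot all be of the kind produced by toric degenerations.

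\subsection{Results}

All toric degenerations in this paper are projective; see Definition \ref{def:toric}. We assume neither simplicity nor local rigidity, the gluing data are arbitrary, and the general fibre may be singular.

\begin{maintheorem}\label{main:none}
Let $Y$ be a hyperk\"ahler manifold of dimension $2n\geq 4$. Suppose that $n$ is even, or that $Y$ is of deformation type $\mathrm{K3}^{[n]}$, $\mathrm{Kum}_n$, $\mathrm{OG6}$ or $\mathrm{OG10}$. Then no toric degeneration has general fibre birational to a deformation of $Y$.
\end{maintheorem}

For instance, the quartic and cube families of K3 surfaces used in \cite{ST} are toric degenerations before their total spaces are resolved. Their relative Hilbert schemes of $n\geq 2$ points cannot be made toric by any base change and birational modification.

Theorem \ref{main:none} does not cover a hypothetical new deformation type with $n$ odd. In that case we prove only necessary conditions for a toric degeneration to exist: a divisibility property of the Fujiki constant (Theorem \ref{thm:numerical}), and the absence of special Lagrangian tori in the vanishing class (Proposition \ref{prop:slag}).

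The source of the obstruction is a general fact about the affine manifolds of the Gross--Siebert programme, which are called tropical manifolds in \cite{GS11}.

\begin{maintheorem}\label{main:pont}
The rational Pontryagin classes of a closed tropical manifold vanish. For $n\geq 2$, no closed tropical manifold is homotopy equivalent to $\CC\PP^n$.
\end{maintheorem}

Finally, consider a good degeneration with logarithmic symplectic form $\sigma$, in the sense of Definition \ref{def:good}. A $2k$-simplex $\tau$ of its dual complex corresponds to an open stratum $S_\tau^\circ$ of the special fibre, along which $\sigma^k/k!$ has a constant residue $P_\tau$. Put
\[
A_k=\frac{1}{(2k)!}\sum_{\dim\tau=2k}|P_\tau|^2\,\chi(S_\tau^\circ),
\]
where $\chi$ is the orbifold Euler characteristic. Thus $A_n$ is a volume of the dual complex, and $A_{n-1}$ is a weighted sum of the charges $\chi(S^\circ_\tau)$ of the surface strata.

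\begin{maintheorem}\label{main:24}
For a good type III degeneration with general fibre a hyperk\"ahler manifold $Y$ of dimension $2n$,
\[
A_{n-1}^{\,n}=(24n)^n\,A_n^{\,n-1}\int_Y\sqrt{\td_Y}.
\]
\end{maintheorem}

For $n=1$ this says that the charges of the components add up to 24 \cite{FM}. In general it is the counterpart for degenerations of Sawon's formula for the discriminant of a Lagrangian fibration \cite{Sawon}. Like that formula, it is deduced from an identity of Hitchin and Sawon.

\subsection{Future directions}
Theorem \ref{main:pont} rests on one feature of tropical manifolds, namely that their local monodromy groups are unipotent. A reconstruction theorem that reaches the known hyperk\"ahler manifolds will have to allow other local models. Natural candidates occur along the diagonals of symmetric powers of affine surfaces, as in \cite{KH}. It would be interesting to have a local formula for $p_1(\CC\PP^n)$ in terms of such singularities.

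\subsection{Organisation}
Section \ref{sec:background} recalls toric degenerations and the facts about hyperk\"ahler manifolds that we need. In Section \ref{sec:tangent} we construct the tangent bundle of a tropical manifold and prove Theorem \ref{main:pont}. Section \ref{sec:fibre} compares the integral cohomology of the dual complex with that of the general fibre and proves Theorem \ref{main:none}. Section \ref{sec:count}, which is independent of the previous two, proves Theorem \ref{main:24}.

\section{Background}\label{sec:background}

We work over $\CC$. The base of a degeneration is a smooth curve $C$ with a point $0$ and a local coordinate $t$. We shrink $C$ around $0$ whenever convenient, and write $X_t$ for the fibres of $\cX\to C$.

\subsection{Toric degenerations and their dual complexes}

\begin{definition}[{\cite[Definition 4.1]{GS06}}]\label{def:toric}
A \emph{toric degeneration} of dimension $N$ is a flat projective morphism $\cX\to C$ of relative dimension $N$, with $\cX$ normal and with irreducible normal general fibre, such that the following hold.
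\begin{enumerate}
\item The fibre $X_0$ is reduced and Gorenstein. Its normalisation is a disjoint union of toric varieties, with conductor the toric boundary. It is recovered from the normalisation by gluing this boundary along an unramified, generically two-to-one map.
\item There is a closed subset $Z\subset\cX$ of relative codimension at least two which contains no toric stratum of $X_0$. Near each point of $X_0\setminus Z$, the function $t$ is \'etale locally a monomial on an affine toric variety, vanishing to order one on each toric divisor.
\end{enumerate}
\end{definition}

These conditions are preserved by finite base change.

\begin{remark}
Gross and Siebert work over a discrete valuation ring, and their reconstruction theorem gives families over $\CC[[t]]$. Theorem \ref{main:none} covers projective families of this kind too. Indeed, after a finite base change, the family, finitely many toric charts and a birational map from the generic fibre to a hyperk\"ahler manifold are all defined over a finitely generated $\CC[t]$-subalgebra $R\subset\CC[[t]]$. By \cite{Artin}, this inclusion is approximated to any order by maps from $R$ to the henselisation of $\CC[t]$ at $0$. A sufficiently close approximation does not kill a given non-zero element of $R$. It therefore gives a toric degeneration over a curve whose general fibre is birational to a hyperk\"ahler manifold of the same deformation type.
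\end{remark}

For a lattice polytope $\tau$, let $\Lambda_\tau$ be its lattice of integral tangent vectors. In what follows a cell may be glued to itself. Its vertices and faces always mean those of the polytope before gluing.

\begin{definition}[{\cite[Definition 1.2]{GS11}, \cite[Definition 1.22]{GS06}}]\label{def:trop}
A \emph{closed tropical manifold} $B$ of dimension $N$ is obtained by gluing finitely many lattice polytopes along faces. Each vertex $v$ carries a complete fan $\Sigma_v$ in $\RR^N$, whose cones are identified with the tangent cones of the cells at $v$. Two vertices $w,w'$ of a maximal cell $\sigma$ then determine a linear isomorphism
\[
A_\sigma^{w'w}\colon\RR^N\xrightarrow{\ \sim\ }\Lambda_{\sigma,\RR}\xrightarrow{\ \sim\ }\RR^N
\]
from the space of $\Sigma_w$ to that of $\Sigma_{w'}$. We require that, if $w,w'$ are vertices of a cell $\omega$, then the maps $A_\sigma^{w'w}$ with $\sigma\supset\omega$ all induce the same map on the quotients by $\Lambda_{\omega,\RR}$.
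\end{definition}

Note that these maps also agree on the subspace $\Lambda_{\omega,\RR}$ itself. We shall use the following description of the special fibre.

\begin{theorem}[{\cite[Section 2.2, Propositions 2.37 and 4.10, Theorem 4.14]{GS06}}]\label{thm:GS}
The dual complex $B$ of a toric degeneration is a closed connected tropical manifold, with the following properties.
\begin{enumerate}
\item Each cell $\tau$ determines a complete toric variety $X_\tau$ of dimension $N-\dim\tau$ and a finite map $X_\tau\to X_0$. For a vertex $v$, the fan of $X_v$ is $\Sigma_v$. The fibre $X_0$ is glued from the $X_\tau$ along inclusions of toric strata, composed with torus translations. It is the disjoint union of the open orbits $X_\tau^\circ$.
\item Let $U_\tau$ be the affine toric variety of the cone over $\tau$. Near any point of $X_\tau^\circ$, the fibre $X_0$ is analytically the product of the toric boundary of $U_\tau$ with a ball. If the point is not in $Z$, then $\cX$ is the product of $U_\tau$ with a ball.
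\item We have $H^i(X_0,\cO_{X_0})\cong H^i(B,\CC)$ for all $i$.
\end{enumerate}
\end{theorem}

\subsection{Hyperk\"ahler manifolds and degenerations}

A \emph{hyperk\"ahler manifold} is a simply connected compact K\"ahler manifold $Y$ such that $H^0(Y,\Omega^2_Y)$ is spanned by a symplectic form. If $\dim Y=2n$, then $\chi(\cO_Y)=n+1$. The Beauville--Bogomolov form $q$ on $H^2(Y,\ZZ)$ satisfies the Fujiki relation
\[
\int_Y\alpha^{2n}=c_Y\,\frac{(2n)!}{2^n n!}\,q(\alpha)^n.
\]
In particular, if $q(e)=0$, then for every class $\theta$ of degree two we have
\begin{equation}\label{eq:fujiki}
\int_Y e^n\theta^n=n!\,c_Y\,q(e,\theta)^n.
\end{equation}
For the known deformation types with $n\geq2$, the invariants are as follows \cite{Rapagnetta}.
\begin{equation}\label{eq:table}
\begin{array}{c|cccc}
 & \mathrm{K3}^{[n]} & \mathrm{Kum}_n & \mathrm{OG6}\ (n=3) & \mathrm{OG10}\ (n=5)\\ \hline
c_Y & 1 & n+1 & 4 & 1\\
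|\operatorname{disc}q| & 2(n-1) & 2(n+1) & 4 & 3
\end{array}
\end{equation}

\begin{lemma}\label{lem:setup}
Suppose that the general fibre $X_t$ of a toric degeneration is birational to a hyperk\"ahler manifold of dimension $2n$.
\begin{enumerate}
\item The variety $X_t$ has canonical singularities. It has a crepant resolution $Y\to X_t$ by a hyperk\"ahler manifold of the same deformation type.
\item The dual complex $B$ is orientable, $b_2(B)\geq 1$ and $\chi(B)=n+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The divisor $K_\cX$ is Cartier, and it is trivial on the normalisation of $X_0$. Hence $K_{X_t}$ is numerically trivial. A resolution of $X_t$ has an effective canonical divisor $G$. The image of $G$ in $X_t$ is numerically trivial, so $G$ is exceptional. By the negativity lemma $G$ equals the discrepancy divisor, so $X_t$ is canonical. A $\QQ$-factorial terminalisation $Y\to X_t$ exists by \cite{BCHM}. It is a minimal model of a hyperk\"ahler manifold, and so it is itself a hyperk\"ahler manifold \cite{Namikawa}, \cite[Section 6]{GLR}. The deformation type is a birational invariant \cite{Huybrechts}.

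Canonical singularities are rational, so $H^i(X_t,\cO)=H^i(Y,\cO)$. By Theorem \ref{thm:GS}(3), flatness gives $\chi(B)=n+1$, and semicontinuity gives $b_2(B)\geq1$ and $b_{2n}(B)\geq 1$.
\end{proof}

The next definition, which follows \cite{ST}, is needed only for Theorem \ref{main:24}.

\begin{definition}\label{def:good}
A \emph{good degeneration} is a proper flat morphism $\cX\to C$ from a smooth variety or Deligne--Mumford stack, such that $X_0$ is a reduced normal crossings divisor and the other fibres are hyperk\"ahler manifolds of dimension $2n$. It is equipped with a form $\sigma\in H^0(\cX,\Omega^2_{\cX/C}(\log X_0))$ such that $\sigma^n$ vanishes nowhere. It is of \emph{type III} if its dual complex has dimension $2n$.
\end{definition}

\section{The tangent bundle of the dual complex}\label{sec:tangent}

Let $B$ be a closed tropical manifold of dimension $N$. Its affine structure is defined only outside a subset of codimension two. In this section we construct a vector bundle on all of $B$, with a connection of nilpotent curvature, and identify it with the topological tangent bundle.

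\subsection{Averaging the transition maps}\label{sec:average}

For a vertex $v$, place each cell at $v$ in the corresponding cone of $\Sigma_v$. The union of their relative interiors is an open set $W_v\subset\RR^N$. We obtain a surjective local homeomorphism
\[
\psi\colon W=\coprod_vW_v\longrightarrow B.
\]
For $b\in B$, let $\tau(b)$ be the cell containing $b$ in its relative interior. Then $\psi^{-1}(b)$ is the set of vertices of $\tau(b)$. Each $w\in\psi^{-1}(b)$ gives a local inverse $\varphi_w$ of $\psi$, which is a piecewise affine chart near $b$. On a maximal cell $\sigma$ at $b$, the linear part of $\varphi_{w'}\circ\varphi_w^{-1}$ is $A^{w'w}_\sigma$.

We choose two partitions of unity, in the following order. Both are taken to be smooth on each simplex of a subdivision of $B$.

First, choose a compactly supported function $\lambda\colon W\to[0,1]$ whose sum over every fibre of $\psi$ is $1$. Put
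\[
I(b)=\psi^{-1}(b)\cap\operatorname{supp}\lambda,
\]
and let $\omega(b)$ be the smallest face of $\tau(b)$ containing the vertices in $I(b)$. For $b'$ in a small enough conical neighbourhood $O_b$ of $b$, the polytope $\tau(b)$ is identified with a face of $\tau(b')$. Since $\operatorname{supp}\lambda$ is compact, we may also assume that $I(b')\subset I(b)$.

Second, cover $B$ by finitely many of these neighbourhoods $O_{b_j}$, and choose a subordinate partition of unity $\rho_j$. For each $j$, choose a maximal cell $\sigma_j$ having $\tau(b_j)$ as a face. If $b\in O_{b_j}$, then $I(b)\subset I(b_j)$, and therefore
\begin{equation}\label{eq:face}
\omega(b)\subset\tau(b_j)\subset\sigma_j.
\end{equation}
We may thus define, for $w,w'\in I(b)$,
\[
a^{w'w}(b)=\sum_j\rho_j(b)\,A_{\sigma_j}^{w'w}.
\]

\begin{proposition}\label{prop:bundle}
The maps $a^{w'w}$ are the transition functions of a real vector bundle $E$ of rank $N$ on $B$. The rational Pontryagin classes of $E$ vanish.
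\end{proposition}

\begin{proof}
Fix $b\in B$. Use one maximal cell containing $\omega(b)$ to identify the copies of $\RR^N$ indexed by $I(b)$. Let $L=\Lambda_{\omega(b),\RR}\subset\RR^N$, and put
\[
\fn=\{\nu\in\operatorname{End}(\RR^N):\operatorname{im}\nu\subset L\subset\ker\nu\}.
\]
The product of any two elements of $\fn$ is zero. By Definition \ref{def:trop},
\begin{equation}\label{eq:unip}
A_\sigma^{w'w}\in1+\fn\qquad\text{for all }w,w'\in I(b)\text{ and all }\sigma\supset\omega(b).
\end{equation}
By \eqref{eq:face}, this applies to every $\sigma_j$ for which $\rho_j$ is not identically zero near $b$. For fixed $j$, the maps $A_{\sigma_j}^{w'w}=1+\nu_j^{w'w}$ satisfy the cocycle condition, which reads
\[
\nu_j^{w''w}=\nu_j^{w''w'}+\nu_j^{w'w}.
\]
This condition is linear, so it is preserved by averaging. Hence the $a^{w'w}$ form a cocycle with values in $1+\fn$ near $b$. Any $w_0\in I(b)$ with $\lambda(w_0)>0$ lies in $I(b')$ for all nearby $b'$, and gives a local trivialisation of the resulting bundle $E$.

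Let $\nabla_w$ be the trivial connection in the frame indexed by $w$, and set $\nabla=\sum_w\lambda(w)\nabla_w$. This is a piecewise smooth connection on $E$. Near $b$, its connection form in the frame $w_0$ is
\[
\sum_w\lambda(w)\,a^{w_0w}\,da^{ww_0},
\]
which has values in $\fn$. So does its curvature $R$, and hence $\det(1+R)=1$. By simplicial Chern--Weil theory \cite{Dupont}, the real Pontryagin classes of $E$ are zero.
\end{proof}

\begin{remark}
Proposition \ref{prop:bundle} is a real analogue of the vanishing of the rational Chern classes of the canonical extension of a flat bundle with unipotent monodromy \cite[Appendix B]{EV}. Patching connections that differ by nilpotent terms is a device used by Goresky and Pardon \cite{GP}. What is special here is that the extension is the tangent bundle, as we show next.
\end{remark}

\subsection{Comparison with the tangent microbundle}

Recall that the tangent microbundle of a topological manifold $B$ is the germ of $B\times B$ along the diagonal, with the first projection \cite{Milnor}.

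\begin{proposition}\label{prop:micro}
The tangent microbundle of $B$ is isomorphic to the microbundle underlying $E$.
\end{proposition}

\begin{proof}
For $w\in I(r)$, let $\iota_w\colon\RR^N\to E_r$ be the corresponding frame. For $(r,s)$ near the diagonal of $B\times B$, put
\[
F(r,s)=\sum_{w\in I(r)}\lambda(w)\,\iota_w\bigl(\varphi_w(s)-\varphi_w(r)\bigr)\in E_r.
\]
This map is continuous, commutes with the projections to $B$, and sends the diagonal bijectively to the zero section. It suffices to show that it is a local homeomorphism at each point $(b,b)$.

Keep the notation of the previous proof. Choose a splitting $\RR^N=L'\oplus L$ and write $\varphi_{w_0}=(x,y)$. Every maximal cell at $b$ contains $\omega(b)$. By \eqref{eq:unip}, all linear parts of $\varphi_w\circ\varphi_{w_0}^{-1}$ therefore lie in $1+\fn$. On a product neighbourhood of $b$, and up to a translation, it follows that
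\[
\varphi_w=\bigl(x,\;y+g_w(x)\bigr)
\]
for a continuous function $g_w$. The maps $a^{w_0w}(r)$ also lie in $1+\fn$. Since the weights $\lambda(w)$ sum to one, in the frame $w_0$ we have
\[
F(r,s)=\bigl(x(s)-x(r),\;y(s)-y(r)+G(r,x(s))\bigr)
\]
for a continuous function $G$. From $r$ and $F(r,s)$ we recover first $x(s)$ and then $y(s)$, both continuously. This gives a local inverse.
\end{proof}

\begin{corollary}\label{cor:top}
The rational Pontryagin classes of $B$ vanish. If $B$ is oriented of dimension $2n$, then:
\begin{enumerate}
\item if $n$ is even, $B$ has signature zero, and so $\chi(B)$ is even;
\item for every $x\in H^2(B,\ZZ)$, the integer $2^n\int_Bx^n$ is divisible by $n!$.
\end{enumerate}
\end{corollary}

\begin{proof}
The rational Pontryagin classes of a topological manifold are those of its tangent microbundle, and they satisfy the Hirzebruch signature formula \cite{Novikov,KS}. So the first assertion and (1) follow from Propositions \ref{prop:bundle} and \ref{prop:micro}. Here we use that the signature and the Euler characteristic have the same parity.

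For (2) we use Milnor's smoothing theorem \cite[Section 5]{Milnor}: if the tangent microbundle of $B$ comes from a vector bundle $E$, then for some $k$ the product $B\times\RR^k$ has a smooth structure with tangent bundle stably isomorphic to $E$. Approximate the projection to $\RR^k$ by a smooth proper map, and let $B'$ be a regular fibre. This is a closed oriented smooth manifold with trivial normal bundle, so its rational Pontryagin classes vanish. The projection $B'\to B$ has degree one. By \cite{AS}, the signature operator of $B'$ twisted by the line bundle with first Chern class $x$ has index
\[
\int_{B'}\exp(2x)=\frac{2^n}{n!}\int_Bx^n,
\]
and this number is therefore an integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:pont}]
It remains to exclude the homotopy type of $\CC\PP^n$. For $n=2$ this follows from Corollary \ref{cor:top}(1). For $n\geq3$ it follows from Corollary \ref{cor:top}(2), since $n!$ does not divide $2^n$.
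\end{proof}

\section{From the dual complex to the general fibre}\label{sec:fibre}

For $n$ even, Theorem \ref{main:none} already follows from Lemma \ref{lem:setup} and Corollary \ref{cor:top}(1). For $n$ odd, we must carry the divisibility of Corollary \ref{cor:top}(2) over to the general fibre. Throughout this section $\cX\to C$ is a toric degeneration of dimension $N$ with dual complex $B$.

\subsection{The vanishing torus}

Let $\check\tau$ be the closed dual cell of $\tau$, taken before any self-gluing. It is a ball, homeomorphic as a stratified space to the quotient of $X_\tau$ by its compact torus. The space $B$ is glued from the $\check\tau$ in the same pattern as $X_0$ is glued from the $X_\tau$. As the dual cells are contractible, induction on dimension gives compatible maps $X_\tau\to\check\tau$, and hence a map
\[
\mu\colon X_0\longrightarrow B.
\]
The preimage in $\cX$ of a small disc around $0$ retracts onto $X_0$. So for small $t\neq0$ we obtain, with any coefficients, a ring homomorphism
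\[
\spe\colon H^*(B)\xrightarrow{\ \mu^*\ }H^*(X_0)\longrightarrow H^*(X_t).
\]

\begin{lemma}\label{lem:torus}
Suppose that $B$ is oriented, and let $u$ generate $H^N(B,\ZZ)$. Then $\spe(u)$ is the class of an embedded real $N$-torus $T$ in the smooth locus of $X_t$.
\end{lemma}

\begin{proof}
Fix a vertex $v$. The class $u$ comes from a generator of $H^N(\check v,\partial\check v)$. Since the dual cells are contractible, our map $(X_v,\partial X_v)\to(\check v,\partial\check v)$ is homotopic, as a map of pairs, to the quotient by the compact torus. Hence $\mu^*u$ is the class of a compact torus $T_0\subset X_v^\circ$.

The morphism $\cX\to C$ is smooth along $X_v^\circ$, so $T_0$ extends to a family of tori over a small disc. The class of this family restricts to $\mu^*u$ on $X_0$. Its restriction to $X_t$ is therefore $\spe(u)$.
\end{proof}

\subsection{Primitivity}

We next show that $\spe$ preserves primitivity in degree two. For Lagrangian fibrations, the analogous statement is a theorem of Kamenova and Verbitsky \cite{KV}. We borrow from them the idea of computing the Euler characteristic of a hypothetical root in two ways. Here the root is a twisted sheaf.

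\begin{proposition}\label{prop:prim}
Suppose that the general fibre $X_t$ has canonical singularities and that $\chi(\cO_{X_t})\neq0$. Let $Y\to X_t$ be a resolution. Then for every prime $p$ the map
\[
H^2(B,\ZZ/p)\xrightarrow{\ \spe\ }H^2(X_t,\ZZ/p)\longrightarrow H^2(Y,\ZZ/p)
\]
is injective.
\end{proposition}

\begin{proof}
The fibres of $Y\to X_t$ are connected and simply connected \cite{Takayama}, so the second map is injective. Represent a class in the kernel of $\spe$ by a $\boldsymbol\mu_p$-gerbe $\cG_B$ on $B$. We must show that $\cG_B$ is trivial.

By proper base change, after replacing $C$ by an \'etale neighbourhood of $0$, the gerbe $\mu^*\cG_B$ extends to a gerbe $\cG$ on $\cX$. A \emph{twisted sheaf} will mean a $\cG$-twisted sheaf of weight one. A trivialisation of $\cG$ is then the same as a twisted line bundle $\cM$ with an isomorphism $\cM^{\otimes p}\cong\cO$. The gerbe is trivial on $X_t$, and hence on the geometric generic fibre. After a finite base change, we may thus fix a trivialisation $\cM$ on $\cX\setminus X_0$. There is also a trivialisation $\cM_\tau$ on each $X_\tau$, since $X_\tau\to B$ factors through $\check\tau$. It is unique up to isomorphism, because $X_\tau$ is simply connected.

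\smallskip
\noindent\emph{Step 1: a twisted Euler characteristic.}
As $\cX$ is quasi-projective, it carries a twisted vector bundle $\cV$ of some rank $r>0$ \cite{deJong}. The bundle $(\cV^\vee)^{\otimes p}$ is untwisted. Classes of rank zero in $K^0(\cX)_\QQ$ are nilpotent, so there is a unique class $\kappa$ of rank $1/r$ with $\kappa^p\cdot[(\cV^\vee)^{\otimes p}]=1$. For a twisted coherent sheaf $\cF$ on a projective scheme $S$ mapping to $\cX$, define
\[
\chi^{\mathrm{tw}}(\cF)=\chi\bigl(S,[\cF\otimes\cV^\vee]\cdot\kappa\bigr).
\]
This is additive, compatible with finite pushforward, and constant in flat families. If $\cM_S$ is a trivialisation of $\cG$ on $S$, then $[\cM_S\otimes\cV^\vee]\cdot\kappa$ has rank one and $p$-th power $1$, so it equals $1$. In that case
\begin{equation}\label{eq:tw}
\chi^{\mathrm{tw}}(\cF)=\chi(S,\cF\otimes\cM_S^{-1}).
\end{equation}

\smallskip
\noindent\emph{Step 2: extending $\cM$.}
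Let $\cL$ be the twisted sheaf on $\cX$ of sections of $\cM$ whose $p$-th power is regular along $X_0$. Locally, where $\cG$ is trivial, $\cM$ defines a $\boldsymbol\mu_p$-torsor on the complement of $X_0$. Then $\cL$ is an eigensheaf of the normalisation of $\cX$ in this torsor, which we call the \emph{local cover}. After a further base change of order $p$, the local covers are \'etale in codimension one, by Abhyankar's lemma. So $\cL$ is reflexive of rank one, and its $p$-th reflexive power is trivial.

The normalisation of $X_0$, with its conductor, is a toric pair. By inversion of adjunction \cite{Kawakita}, the pair $(\cX,X_0)$ is log canonical. As the general fibre is canonical, $\cX$ is klt. Hence $\cL$ is Cohen--Macaulay \cite[Corollary 5.25]{KM}, and so is $\cL_0=\cL/t\cL$. By flatness and \eqref{eq:tw},
\begin{equation}\label{eq:nonzero}
\chi^{\mathrm{tw}}(\cL_0)=\chi(\cO_{X_t})\neq0.
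\end{equation}

\smallskip
\noindent\emph{Step 3: restriction to the strata.}
Let $v$ be a vertex, and let $M_v$ be the character lattice of $X_v^\circ$. The variety $\cX$ is smooth along $X_v^\circ$, so $\cL$ is invertible there. Thus $\cL\otimes\cM_v^{-1}$ defines a $\boldsymbol\mu_p$-torsor on the torus $X_v^\circ$. This torsor is obtained by adjoining a monomial $z^{a_v}$, for a unique $a_v\in\frac1pM_v/M_v$.

Call a cell $\tau$ \emph{unramified} if the local cover is \'etale at the general point of $X_\tau^\circ$. This point is not in $Z$. By Theorem \ref{thm:GS}(2), the local fundamental group of $\cX\setminus X_0$ there is $\Lambda_\tau\oplus\ZZ$. If $v$ is a vertex of $\tau$, the quotient of this group by the loop around $X_v$ is $\Lambda_\tau$, which is the local fundamental group of $X_v^\circ$. Therefore $\tau$ is unramified if and only if $a_v$ is integral on $\Lambda_\tau$.

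In particular, a maximal cell at $v$ is unramified if and only if $a_v=0$. Since $B$ is connected, either all of the $a_v$ vanish or none does.

For ramified $\tau$, put $\cF_\tau=0$. For unramified $\tau$, let $\cF_\tau$ be the twisted sheaf on $X_\tau$ of rational sections of $\cL|_{X_\tau}$ whose $p$-th power is regular. In the latter case $a_v$ has a representative vanishing on $\Lambda_\tau$. Adjoining $z^{a_v}$ then defines a $\boldsymbol\mu_p$-cover of $X_\tau$, \'etale over $X_\tau^\circ$, and $\cF_\tau\otimes\cM_\tau^{-1}$ is its eigensheaf for a non-trivial character.

\smallskip
\noindent\emph{Step 4: a resolution.}
Let $\cC^k$ be the direct sum of the pushforwards to $X_0$ of the $\cF_\tau$ with $\dim\tau=k$. Restriction, with the signs of the cellular cochain complex, gives a complex
\begin{equation}\label{eq:res}
0\longrightarrow\cL_0\longrightarrow\cC^0\longrightarrow\cC^1\longrightarrow\cdots\longrightarrow\cC^N\longrightarrow0.
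\end{equation}
We claim that it is exact. Away from $Z$, the local cover is toric, and its special fibre is its reduced toric boundary. The structure sheaf of this boundary is resolved by those of its strata: in each weight the resolution is the augmented cochain complex of a polytope. The group $\boldsymbol\mu_p$ acts trivially on the ramified strata, so \eqref{eq:res} is an eigenspace of this resolution. It is thus exact away from $Z$.

Now take any point of $X_\tau^\circ$. Near it, $X_0$ is the product of the boundary of $U_\tau$ with a ball $D\subset X_\tau^\circ$. By Step 3, the terms of $\cC^\bullet$ are determined by torsors on the open orbits, and its differentials by isomorphisms between such torsors. Since $D$ is simply connected, these data are pulled back from the first factor, and so is $\cC^\bullet$. It follows that the support of each cohomology sheaf of $\cC^\bullet$ is a union of strata. In positive degree this support lies in $Z$, so it is empty.

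Finally, $\cL_0\to\ker(\cC^0\to\cC^1)$ is an isomorphism outside $Z\cap X_0$, which has codimension at least two. Its source is Cohen--Macaulay and its target is torsion-free, so it is an isomorphism. This proves the claim.

\smallskip
\noindent\emph{Step 5: conclusion.}
Suppose that none of the $a_v$ vanishes. For unramified $\tau$, the cover of $X_\tau$ in Step 3 is then a connected complete toric variety. The cohomology of its structure sheaf consists of the constants, so $\cF_\tau\otimes\cM_\tau^{-1}$ has no cohomology. By \eqref{eq:tw} and \eqref{eq:res} we get $\chi^{\mathrm{tw}}(\cL_0)=0$, which contradicts \eqref{eq:nonzero}.

Hence all of the $a_v$ vanish. Every cell is then unramified, and the $\cF_\tau$ are trivialisations of $\mu^*\cG_B$ on the $X_\tau$, compatible under restriction. Both $X_\tau$ and $\check\tau$ are connected and simply connected. So pullback is an equivalence between the groupoids of trivialisations on $\check\tau$ and on $X_\tau$. We obtain compatible trivialisations of $\cG_B$ on all dual cells, and these glue to a trivialisation on $B$.
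\end{proof}

\subsection{The obstruction}

\begin{theorem}\label{thm:numerical}
Suppose that the general fibre of a toric degeneration is birational to a hyperk\"ahler manifold of dimension $2n$, and let $Y\to X_t$ be as in Lemma \ref{lem:setup}. Then $n$ is odd. Moreover, there are a primitive isotropic class $e\in H^2(Y,\ZZ)$ and a non-zero integer $\delta$, divisible by the odd part of $n!$, such that
\[
e^n=\delta\,[T]\qquad\text{and}\qquad c_Y\,q(e,\theta)^n\in\delta\ZZ\quad\text{for all }\theta\in H^2(Y,\ZZ).
\]
\end{theorem}

\begin{proof}
By Lemma \ref{lem:setup}, $B$ is orientable and $\chi(B)=n+1$. So $n$ is odd, by Corollary \ref{cor:top}(1).

Since $b_2(B)\geq1$, we may choose $x\in H^2(B,\ZZ)$ which is non-zero and primitive modulo torsion. Its reduction modulo every prime is non-zero. By Proposition \ref{prop:prim}, the pullback $e$ of $\spe(x)$ to $Y$ is non-zero and primitive. As $x^{2n}=0$, the Fujiki relation gives $q(e)=0$.

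Put $\delta=\int_Bx^n$. It is divisible by the odd part of $n!$, by Corollary \ref{cor:top}(2). A crepant resolution is an isomorphism over the smooth locus, so the torus $T$ of Lemma \ref{lem:torus} lies in $Y$, and $e^n=\delta[T]$. By \eqref{eq:fujiki},
\begin{equation}\label{eq:period}
n!\,c_Y\,q(e,\theta)^n=\delta\int_T\theta^n.
\end{equation}
In particular $\delta\neq0$. The ring $H^*(T,\ZZ)$ is an exterior algebra, in which the $n$-th power of any class of degree two is divisible by $n!$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:none}]
Suppose that such a toric degeneration exists. By Theorem \ref{thm:numerical}, $n$ is odd, so $n\geq3$ and $Y$ is of known type. Let $p$ be a prime dividing $n$. It is odd, so it divides $\delta$. By \eqref{eq:table}, it divides neither $c_Y$ nor the discriminant of $q$. As $e$ is primitive, there is then an integral class $\theta$ with $q(e,\theta)$ prime to $p$. So $c_Y\,q(e,\theta)^n$ is prime to $p$, contradicting Theorem \ref{thm:numerical}.
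\end{proof}

We end this section with a second constraint on the case left open. The metric form of the SYZ picture \cite{Li} predicts special Lagrangian tori in the class of $T$. Wherever that prediction holds, the conclusion of Theorem \ref{main:none} holds too.

\begin{proposition}\label{prop:slag}
In the situation of Theorem \ref{thm:numerical}, suppose that $n\geq2$. Then no Ricci-flat K\"ahler metric on $Y$ admits an embedded special Lagrangian torus homologous to $T$.
\end{proposition}

\begin{proof}
Suppose that $T'$ is such a torus. Let $\omega_I,\omega_J,\omega_K$ be the K\"ahler forms of the metric, where $I$ is the given complex structure. Rotate $J$ and $K$ so that $q(e,\omega_K)=0$. Formula \eqref{eq:period} holds for complex classes, so
\[
\operatorname{vol}(T')=\frac1{n!}\Bigl|\int_{T'}(\omega_J+i\omega_K)^n\Bigr|=\frac1{n!}\Bigl|\int_{T'}\omega_J^n\Bigr|.
\]
By the equality case of Wirtinger's inequality, $T'$ is a complex submanifold of $(Y,J)$. It is holomorphic Lagrangian, since $\omega_I$ vanishes on it. Being K\"ahler and diffeomorphic to a torus, it is a complex torus \cite{Catanese}.

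A Lagrangian complex torus in a hyperk\"ahler manifold is a smooth fibre of a Lagrangian fibration \cite{GLR,HW,Matsushita}. The base of such a fibration is $\PP^n$ by \cite{OpenAI,Liu}; see \cite[Section 2.1]{FWZ}. Hence $[T]=\pm h^n$ for an integral isotropic class $h$. By \eqref{eq:fujiki}, $h$ is proportional to $e$, and so it is an integer multiple of $e$. Thus $\delta=\pm1$. But $n\geq3$, so $3$ divides $\delta$.
\end{proof}

\section{Counting the singularities}\label{sec:count}

Let $\cX\to C$ be a good type III degeneration, and put $N=2n$. For an $m$-simplex $\tau$ of the dual complex, let $S_\tau$ be the normalisation of the corresponding closed stratum. It is smooth, proper and connected of dimension $N-m$, and $S_\tau^\circ$ is the complement of a normal crossings divisor $\partial S_\tau$. There is a residue sequence
\begin{equation}\label{eq:residue}
0\longrightarrow\Omega^1_{S_\tau}(\log\partial S_\tau)\longrightarrow\Omega^1_{\cX/C}(\log X_0)|_{S_\tau}\longrightarrow\mathcal R_\tau\longrightarrow0.
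\end{equation}
Here $\mathcal R_\tau$ is a flat bundle of rank $m$, whose monodromy comes from permuting the $m+1$ branches of $X_0$. So a relative logarithmic $m$-form $\alpha$ has a residue $\alpha_\tau$, which is a holomorphic function on $S_\tau$ defined up to sign. It is constant, because $S_\tau$ is proper. The number $P_\tau$ of the introduction is the residue of $\sigma^k/k!$, where $m=2k$.

\subsection{Localisation on the strata}

For $m=N$, the following lemma is the usual asymptotic formula for the volume; compare \cite{BJ}.

\begin{lemma}\label{lem:asymp}
Let $m$ be even, let $\alpha$ be a relative logarithmic $m$-form, and let $\gamma$ be a smooth $(N-m,N-m)$-form on $\cX$. Put $\ell=-\log|t|$. Then
\[
\lim_{t\to0}\frac1{(4\pi\ell)^m}\int_{X_t}\gamma\wedge\alpha\wedge\bar\alpha=\frac1{m!}\sum_{\dim\tau=m}|\alpha_\tau|^2\int_{S_\tau}\gamma.
\]
\end{lemma}

\begin{proof}
Using a partition of unity, we may work in an orbifold chart which is a unit polydisc, with coordinates $z_0,\dots,z_N$ and $t=z_0\cdots z_r$. We may also assume that $\gamma=g\,dz_I\wedge d\bar z_J$, where $g$ has compact support and $|I|=|J|=N-m$.

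In a logarithmic frame, the integrand is bounded by a constant times the product of the $|z_i|$ with $i\leq r$ and $i\in I\cup J$. The numbers $-\log|z_i|$, for $i\leq r$, range over a simplex of size $\ell$. If $s$ of the indices $0,\dots,r$ lie outside $I\cup J$, the integral is therefore $O(\ell^{s-1})$. We have $s\leq m+1$. Equality holds only when $I=J$ and the complement of $I$ is contained in $\{0,\dots,r\}$. In all other cases $\gamma$ also restricts to zero on the strata of dimension $N-m$, so both sides vanish.

We may thus assume that $m\leq r$ and $I=J=\{m+1,\dots,N\}$. Then
\[
dz_I\wedge\alpha=h\,dz_I\wedge d\log z_1\wedge\dots\wedge d\log z_m,
\]
where $h$ is holomorphic and equals $\pm\alpha_\tau$ on $\{z_0=\dots=z_m=0\}$. Fix general values of the coordinates $z_I$. On the corresponding slice of $X_t$, the measure $\prod_{j=1}^m i\,d\log z_j\wedge d\log\bar z_j$ has mass at most $(4\pi\ell)^m/m!$, and asymptotic to this value. After division by $\ell^m$, it concentrates at $z_0=\dots=z_m=0$. The lemma follows by dominated convergence in the variables $z_I$.
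\end{proof}

\subsection{The charge formula}

\begin{proof}[Proof of Theorem \ref{main:24}]
Choose a Hermitian metric on the relative logarithmic tangent bundle, and let $\gamma$ be its Chern form $c_{2n-2k}$. If $\dim\tau=2k$, then \eqref{eq:residue} and the logarithmic Gauss--Bonnet formula give $\int_{S_\tau}\gamma=\chi(S_\tau^\circ)$. On $X_t$, put $\omega=\sigma+\bar\sigma$. The part of $\omega^{2k}/(2k)!$ of type $(2k,2k)$ is $\sigma^k\bar\sigma^k/(k!)^2$. Lemma \ref{lem:asymp}, applied to $\alpha=\sigma^k/k!$, therefore gives
\begin{equation}\label{eq:limit}
A_k=\lim_{t\to0}\frac1{(4\pi\ell)^{2k}}\int_{X_t}c_{2n-2k}\,\frac{\omega^{2k}}{(2k)!}.
\end{equation}

The form $\omega$ is one of the K\"ahler forms of a hyperk\"ahler metric on $X_t$. Hitchin and Sawon \cite{HS} prove that the curvature of such a metric satisfies
\[
\|R\|^{2n}=(192\pi^2n)^n\operatorname{vol}(X_t)^{n-1}\int_{X_t}\sqrt{\td},\qquad\text{where}\quad\|R\|^2=8\pi^2\int_{X_t}c_2\,\frac{\omega^{2n-2}}{(2n-2)!}.
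\]
In other words,
\[
\Bigl(\int_{X_t}c_2\,\frac{\omega^{2n-2}}{(2n-2)!}\Bigr)^{n}=(24n)^n\Bigl(\int_{X_t}\frac{\omega^{2n}}{(2n)!}\Bigr)^{n-1}\int_{X_t}\sqrt{\td}.
\]
Divide both sides by $(4\pi\ell)^{2n(n-1)}$, and apply \eqref{eq:limit} with $k=n-1$ and $k=n$.
\end{proof}

\begin{example}
For manifolds of type $\mathrm{K3}^{[n]}$ we have $\int\sqrt{\td}=(n+3)^n/(4^nn!)$; see \cite{Sawon}. Rescale $\sigma$ so that $A_n=1/n!$, which is the volume of $\CC\PP^n$ when a line has area one. By \eqref{eq:limit} we have $A_{n-1}\geq 0$, so Theorem \ref{main:24} gives
\[
A_{n-1}=\frac{6(n+3)}{(n-1)!}.
\]
This is the volume of a hypersurface of degree $6(n+3)$ in $\CC\PP^n$. For $n=1$ we recover 24 points on a sphere. For the two degenerations of fourfolds in \cite{ST}, the degree is 30.
\end{example}

\end{document}
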